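# The Smoothed Complexity of Primal–Dual Interior-Point Methods Is Linear in the Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Primal–dual interior-point methods are standard solvers for linear programs with $d$ variables and $n$ constraints. Their iteration bounds contain a factor $\sqrt n$, even after Gaussian perturbation of the data, although observed iteration counts grow roughly logarithmically. We determine how much of this gap smoothed analysis can close, as a function of $d$. The upper bound uses the law of a constraint given the central point, which we obtain by a change of variables in the optimality conditions. We show that, with noise of standard deviation $\sigma$: (i) a predictor–corrector method reduces the duality gap by a constant factor in $O(d\sigma^{-4}\log^5 n)$ expected Newton steps; (ii) on some programs, every wide-neighborhood method built on the usual Newton directions needs more than $d/\log n$ steps, for any $\sigma\le(\log n)^{-2}$; (iii) the smoothed complexity of these methods is therefore linear in $d$ up to factors polynomial in $\log n$ and $1/\sigma$, and is not polylogarithmic.

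*Keywords:* linear programming, interior-point methods, smoothed analysis, randomization

## 1 Introduction

Primal–dual path following is a common way to solve the pair of linear programs
$$\max\{c^\top x: Ax\le b\},\qquad \min\{b^\top y: A^\top y=c,\ y\ge0\},\tag{1}$$
where $A$ has rows $a_1,\dots,a_n\in\mathbb R^d$. Write $s=b-Ax$. We call $(x,y)$ an *interior pair* if $s>0$, $y>0$ and $A^\top y=c$, and we call $\mu=s^\top y/n$ its *gap*. If an interior pair exists and $A$ has rank $d$, then for each $\mu>0$ exactly one interior pair has $s_iy_i=\mu$ for all $i$. These *central points* form the central path. Newton steps along it halve the gap in $O(\sqrt n)$ iterations (Wright, 1997).

Far fewer iterations are seen in computations. For the simplex method, Spielman and Teng (2004) explained a similar discrepancy by adding Gaussian noise of size $\sigma$ to an arbitrary input. For interior-point methods, Spielman and Teng (2003) and Dunagan et al. (2011) showed that noise controls the condition number, which gives $O(\sqrt n\log(n/\sigma))$ iterations. This left open whether noise also removes the factor $\sqrt n$ and yields a polylogarithmic bound.

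We answer the question for the standard class of primal–dual methods. The factor $\sqrt n$ can be replaced by $d$ times a polynomial in $\log n$ and $1/\sigma$. The factor $d$ is necessary.

The upper bound treats the noise in the objective as a randomization variable. The optimality conditions express $c$ as a function of the central point, so the known density of $c$ gives the joint density of the central point and the constraints. Under this law, a single constraint is almost uncorrelated with the direction of the path. The lower bound is a counting argument: a run must come very close to order $d$ random hyperplanes, and each step supplies only two parameters with which to aim.

### 1.1 Related work and contributions

Worst-case lower bounds include the $\Omega(n^{1/3})$ bound of Todd and Ye (1996) for long-step methods, the redundant Klee–Minty cubes of Deza et al. (2008), and the examples of Allamigeon et al. (2018). These programs are tuned at a precision much finer than the noise allowed here. Our example borrows from Deza et al. the use of many redundant constraints to press the path against a few others.

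Dedieu et al. (2005) proved that the total curvature of the central path is $O(d)$ on average over the cells of an arrangement, but this quantity does not bound iteration counts. Allamigeon et al. (2022) bound the iterations of a different method by the length of a simplex path times a polynomial in $n$.

Our contributions are the following.

1. We give a smoothed iteration bound for the logarithmic barrier that is linear in $d$ and polylogarithmic in $n$. It has the form of the smoothed bounds for the simplex method, such as the $O(\sigma^{-1/2}d^{11/4}\log^{7/4}n)$ bound of Bach and Huiberts (2025).
2. We give a lower bound that matches it in $d$ and survives noise as large as $(\log n)^{-2}$. Step lengths and centering parameters may be chosen with full knowledge of the perturbed data.
3. Lee and Sidford (2014) reweight the barrier and need only $\tilde O(\sqrt d)$ iterations. Our lower bound shows that smoothing cannot substitute for this reweighting.

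We study path following from a central starting point, and do not treat initialization or final rounding. The lower bound concerns programs with $n\ge d^4\operatorname{polylog}n$. It does not cover higher-order corrections or unequal primal and dual step lengths. We do not claim that the power of $\sigma$ is optimal.

Section 2 describes the model and Section 3 states the bounds. Section 4 analyzes the proposed method, and Section 5 constructs the hard program. All proofs are in the Appendix.

## 2 The randomized linear program

Let $n\ge\max(d+1,3)$, $L=\log n$ and $0<\sigma\le1$. The vectors $f_i=(a_i,b_i)$ and $c$ are independent, with
$$f_i\sim N_{d+1}(\bar f_i,\sigma^2I),\qquad c\sim N_d(\bar c,\sigma^2I),\qquad\|\bar f_i\|\le1,\quad\|\bar c\|\le1 .$$
Products and quotients of vectors are componentwise, and $\|\cdot\|$ is the Euclidean norm. The symbols $C$ and $\lesssim$ hide absolute constants. In the lower bound these may depend on the parameter $\gamma$ below.

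A *Newton step* with step length $\alpha\in[0,1]$ and centering parameter $\beta\in[0,1]$ adds to an interior pair the solution of
$$\Delta s=-A\Delta x,\qquad A^\top\Delta y=0,\qquad y\Delta s+s\Delta y=\alpha(\beta\mu\mathbf 1-sy).\tag{2}$$
Put $w=sy$, $p=\Delta s/s$, $q=\Delta y/y$ and $\psi=\alpha(\beta\mu/w-\mathbf 1)$. Then $p$ is the least-squares fit of $\psi$ on the rows $a_i/s_i$ with weights $w_i$, and $q=\psi-p$ is the residual. After the step,
$$w^+=w(\mathbf 1+\psi+pq),\qquad \mu^+=(1-\alpha+\alpha\beta)\mu .\tag{3}$$

**Definition 1 (Admissible run).** Let $\gamma\in(0,1)$. A sequence of interior pairs is a *$\gamma$-admissible run* if each pair arises from the previous one by a Newton step, and every pair satisfies $w\ge\gamma\mu\mathbf 1$.

This class contains the usual short-step and long-step methods (Wright, 1997) and the predictor–corrector method of Mizuno et al. (1993).

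## 3 Complexity bounds

Call an interior pair *centered* if $\|w/\mu-\mathbf 1\|\le1/(4n)$, and let $J=1+\lceil\log_2\log_2(4n)\rceil$. The following variant of the method of Mizuno et al. does not need to know $\sigma$.

> **Attempt$(h)$.** From a centered pair, take a predictor step with $(\alpha,\beta)=(1-e^{-h},0)$, then $J$ corrector steps with $(\alpha,\beta)=(1,1)$. The attempt succeeds if this run is $1/2$-admissible and ends at a centered pair.
>
> **Cross$(h)$.** Make Attempt$(h)$. If it fails, discard it and call Cross$(h/2)$ twice.

Calling Cross$(1)$ $k$ times multiplies the gap by $e^{-k}$. We count all Newton steps, including discarded ones. The count is zero if (1) has no interior pair.

**Theorem 1 (Upper bound).** *Fix the means, $\mu_0>0$ and $k\ge1$. From any centered pair with gap $\mu_0$, the expected number of Newton steps in $k$ calls of* Cross$(1)$ *is at most $Ckd\sigma^{-4}L^5$.*

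**Theorem 2 (Lower bound).** *For every $\gamma\in(0,1)$ there is a constant $C$ with the following property. Suppose that $d\ge CL$, $n\ge d^4L^C$ and $0<\sigma\le L^{-2}$. Then there are means and a number $\mu_0>0$ such that, with probability at least $1-C/n$, program (1) has an interior pair, and every $\gamma$-admissible run from the central point with gap $\mu_0$ needs more than $d/L$ steps to reach gap $\mu_0/(CL)$.*

Take $\gamma\le1/2$ and $\sigma=L^{-2}$ in the range of Theorem 2. The best possible smoothed number of steps for reducing the gap by the factor $CL$ then lies between $d/(2L)$ and $O(dL^{14})$. For the largest permitted $d$, the lower bound is $n^{1/4}/\operatorname{polylog}n$. In particular, no bound polynomial in $\log(n/\sigma)$ holds.

## 4 Analysis of the proposed method

Attempts with $h$ below a small multiple of $n^{-1/2}$ always succeed (Proposition 4). We may therefore assume that
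$$n\ge C_0d^2L^6\sigma^{-8}\tag{4}$$
for a large constant $C_0$. Define
$$D=\sqrt{dL},\qquad\delta=\sigma/\sqrt L,\qquad r_0=d\sqrt L/(\sigma n)\le\delta .$$

Fix $\mu>0$. At the central point with gap $\mu$, put $z=(-x,1)$, so that $s_i=f_i^\top z$, and
$$r_i=\frac{s_i}{\|z\|},\qquad H=\sum_j\frac{a_ja_j^\top}{s_j^2},\qquad \ell_i=\frac{a_i^\top H^{-1}a_i}{s_i^2},\qquad u_i=\frac{a_i^\top H^{-1}c}{\mu s_i}.$$
Thus $r_i$ is a normalized slack and $\ell_i$ is a leverage score. The vector $u$ is the least-squares fit of $\mathbf 1$ on the rows $a_i/s_i$. It is also the tangent of the path, since $u_i=d\log s_i/d\log\mu$. We write $H_{-i}$ for $H$ without its $i$th term. Statements about these quantities refer to the event that an interior pair exists, and sums involving them are zero otherwise.

### 4.1 The regularity event

Let $\nu$ be the unit vector in the direction of $\sum_j\bar f_j$, chosen arbitrarily if this sum vanishes. Let $\mathcal G_i$ be the following event, which does not involve $f_i$.

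- (a) For all unit vectors $v\in\mathbb R^{d+1}$ and $\xi\in\mathbb R^d$, at least $n/2$ indices $j\ne i$ have $|f_j^\top v|\le5$ and $|a_j^\top\xi|\ge\sigma/10$.
- (b) Every unit vector $v$ with $f_j^\top v\ge0$ for all $j\ne i$ has $\nu^\top v\ge\sigma/40$.

Let $\mathcal G$ be the event that all $\mathcal G_i$ hold, that $\|c\|\le CD$ and $\max_j\|f_j\|\le CD$, and that the following holds.

- (c) Every unit vector $v$ with $f_j^\top v\ge0$ for all $j$ has $f_j^\top v\le2\delta$ for at most $CdL$ indices.

**Lemma 1 (Regularity).** *Under (4), $\mathbb P(\mathcal G)\ge1-n^{-2}$.*

By (a), on $\mathcal G_i$ we have
$$\|H_{-i}^{-1}\|\lesssim\frac{\|z\|^2}{\sigma^2n}.\tag{5}$$

### 4.2 The randomization map

The vector $H^{-1}c$ depends on $a_i$ through the central point. Bounding $u_i$ by the Cauchy–Schwarz inequality would cost a factor $\sqrt d$. We avoid this loss by changing variables from $c$ to $x$. This device is used in randomized selective inference (Tian Harris et al., 2016; Guglielmini et al., 2025).

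**Proposition 1 (Randomization map).** *Let $\pi_f$ and $\pi_c$ be the densities of $(f_1,\dots,f_n)$ and $c$. On the event that an interior pair exists, $(f_1,\dots,f_n,x)$ has density*
$$\pi_f(f_1,\dots,f_n)\,\pi_c\Big(\mu\sum_j a_j/s_j\Big)\,\mu^d\det H\;\mathbb 1\{s>0\}.$$

**Proposition 2 (Tangent bound).** *Under (4), there is an event $\mathcal G(\mu)\subseteq\mathcal G$ of probability at least $1-2n^{-2}$ on which, for all $i$ with $r_i>r_0$,*
$$|u_i|\lesssim\frac1\sigma+\frac{\sqrt L}{\sigma}\,\frac{1-\ell_i}{r_i}.$$

### 4.3 Nearly tight constraints

The factor $1-\ell_i$ matters. Near an optimal vertex, $d$ slacks are arbitrarily small, but their leverage scores are close to one. Small slacks whose leverage is bounded away from one are rare.

**Proposition 3 (Nearly tight constraints).** *Under (4), for $0<r\le\delta$,*
$$\mathbb E\Big[\mathbb 1_{\mathcal G}\sum_{i:\,r_i\le r}(1-\ell_i)\Big]\lesssim dL\Big(\frac{r\sqrt L}{\sigma^2}+\frac1{\sigma^4n}\Big).\tag{6}$$
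*Consequently $\mathbb E[K\mathbb 1_{\mathcal G}]\lesssim dL^3\sigma^{-4}$, where*
$$K=\frac{dL^3}{\sigma^4}+\frac{\sqrt L}\sigma\sum_{r_0<r_i\le\delta}\frac{1-\ell_i}{r_i}+\Big(n\sum_{r_i\le r_0}(1-\ell_i)\Big)^{1/2}.$$

### 4.4 Successful attempts

**Proposition 4 (Step size).** *There is an absolute constant $h_0>0$ such that* Attempt$(h)$ *succeeds from every centered pair with gap $\mu$ in each of the following cases: (i) $h\le h_0/\sqrt n$; (ii) condition (4) and $\mathcal G(\mu)$ hold, and $h\le h_0/K$.*

In case (ii) the predictor may leave the usual Euclidean neighborhood of the path. We show that the correctors still converge quadratically, in a norm that combines $\ell_2$ and $\ell_\infty$.

## 5 A program on which every run is long

Assume the hypotheses of Theorem 2, with $C$ large, so that $d$ and $n$ are large too. Let $\rho=1/L$ and $m=C_1d$ for a large integer constant $C_1$. Call the constraints $i\le m$ *inner* and the others *outer*.

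Take $\bar a_i=0$ for all $i$ and $\bar c=0$. Let $\bar b_i=1$ for outer constraints. For inner constraints, draw $\bar b_i$ independently and uniformly from $[\rho,2\rho]$. These values are fixed by averaging at the end.

Newton steps commute with rescaling. We replace $x$ by $\sigma x$, and then multiply $c$, $y$ and $\mu$ by $n/\sqrt d$. Now the $a_i$ are standard Gaussian vectors, and $c\sim N_d(0,n^2I/d)$.

**Lemma 2 (Gaussian design).** *There is a constant $\theta>0$ such that, with probability $1-O(1/n)$, the following hold for all unit vectors $\xi$.*

- *(a) $n^{-1}\sum_i(a_i^\top\xi)^2\ge3/4$, $\ n^{-1}\sum_i(a_i^\top\xi)^8\lesssim1$, $\ \|\sum_ia_i\|\lesssim\sqrt{nd}$, and $n/2\le\|c\|\le2n$.*
- *(b) $\sum_{i\in I}(a_i^\top\xi)^2\lesssim d+|I|L$ for every index set $I$.*
- *(c) $\sum_{i\le m}(a_i^\top\xi)^2\lesssim d$ and $\max_{i\le m}a_i^\top\xi\ge1$.*
- *(d) The distance from $c$ to the span of any $\theta d$ or fewer inner rows together with $dL^{-3/2}$ or fewer outer rows is at least $n/4$.*

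Fix such $A$ and $c$. Call $b$ *regular* if $b_i\in[\rho/2,3\rho]$ for inner $i$ and $|b_i-1|\le3\rho^{3/2}$ for outer $i$. Since $\sigma\le L^{-2}$, this has probability $1-O(1/n)$. For regular $b$ the origin is strictly feasible, and by (c) every feasible point has $\|x\|\le3\rho$. Hence an interior pair exists.

Let $\mu_0=C_2L$, with $C_2$ a large constant, and let $\mu_*\in(0,1)$ be a small constant chosen after $C_2$. A *short run* is a $\gamma$-admissible run for a regular $b$ that starts at the central point with gap $\mu_0$, has at most $d$ steps, and keeps its gap at least $\mu_*$. Put
$$\Gamma=\frac{2\mu_0}{\gamma^3\mu_*}\lesssim L,\qquad \eta=\frac1{dL^4}.$$

An outer index $i$ is *wild* at $x$ if $|a_i^\top x|>1/20$. By (b), the number $N$ of wild indices at a feasible point satisfies $N\lesssim(d+NL)\rho^2$, so $N\lesssim d\rho^2$. Let $R$ be the set of outer indices that are never wild during the run. Its complement has size $O(d^2)$. Write $|v|_t=(n^{-1}\sum_{i\in R}|v_i|^t)^{1/t}$, and let $e_k=w_k-\mu_k\mathbf 1$ at iterate $k$.

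**Lemma 3 (Bounds along a run).** *In a short run, $w_k\le(\mu_0/\gamma)\mathbf 1$ and $s_{k+1}\ge s_k/\Gamma$. Moreover, with a constant independent of $\mu_*$,*
$$\sum_k\mu_k\|\Delta x_k\|+\sum_k\alpha_k|e_k|_8+\max_k|e_k|_8\lesssim1.$$

Say that an inner constraint is *touched* at an iterate if its slack is at most $\Gamma\eta$.

**Lemma 4 (Many constraints are touched).** *At most $\theta d/2$ inner constraints are touched at the start of a short run. More than $\theta d$ are touched at any iterate with gap $\mu_*$.*

The last ingredient says that a run is almost unaffected by constraints it has not yet approached.

**Proposition 5 (Stability).** *Let $b$ and $\tilde b$ be regular and agree outside a set $U$ of inner indices. Consider short runs of $k$ steps for $b$ and $\tilde b$ whose parameters $\alpha_j,\beta_j$ differ by at most $n^{-2}$. If the constraints in $U$ have slack at least $\eta$ at all iterates of both runs, then $\max_i|a_i^\top(x_k-\tilde x_k)|\le\eta$.*

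A constraint can therefore be touched for the first time only if its offset falls in a short interval, determined by the step parameters and by the constraints touched earlier. There are too few choices of parameters to arrange this for order $d$ constraints.

## Appendix: Proofs

We use Gaussian tail bounds and two standard facts (see Vershynin, 2018).

- **(F1)** For $N$ independent points and a class of sets of VC dimension $O(d)$, all empirical frequencies are within $C\sqrt{d/N}+t$ of their expectations with probability at least $1-e^{-2Nt^2}$. The usual symmetrization proof does not require identical distributions.
- **(F2)** For an $N\times d$ standard Gaussian matrix and fixed $j\ge2$, the $\ell_2\to\ell_j$ norm is at most $C(\sqrt d+N^{1/j})+t$, and the least singular value is at least $\sqrt N-\sqrt d-t$. Each holds with probability at least $1-e^{-t^2/2}$.

**Proof of Lemma 1.** For fixed $v$ and $\xi$, each index satisfies $\sigma/10\le|f_j^\top v|\le5$ and $|a_j^\top\xi|\ge\sigma/10$ with probability at least $0.8$. By (F1), except with probability $e^{-\Omega(n)}$, at least $0.7n$ indices do so for all $v$ and $\xi$. This gives (a). It also gives $\sum_{j\ne i}f_j^\top v\ge n\sigma/20$ for $v$ as in (b).

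Except with probability $n^{-3}$, the norm bounds in $\mathcal G$ hold and $\|\sum_j(f_j-\bar f_j)\|\lesssim\sigma\sqrt nD$. By (4), $(\sum_j\bar f_j)^\top v\ge n\sigma/40$. Since $\|\sum_j\bar f_j\|\le n$, (b) follows.

For (c), take a net of the sphere with mesh $\delta/(CD)$ and size $e^{O(dL)}$. If (c) fails while the norm bounds hold, then some net point $v_0$ has no index with $f_j^\top v_0<-\delta$, and more than $CdL$ indices with $f_j^\top v_0\le3\delta$. Since $\delta=\sigma/\sqrt L$, comparison of Gaussian tails gives
$$\mathbb P(f_j^\top v_0\le3\delta)\lesssim\mathbb P(f_j^\top v_0<-\delta)+1/n .$$
Let $\Lambda=\sum_j\mathbb P(f_j^\top v_0<-\delta)$. If $\Lambda\ge C'dL$, the first requirement on $v_0$ has probability at most $e^{-C'dL}$. Otherwise Chernoff's inequality gives the same bound for the second, once the constant in (c) is large. A union bound with $C'$ large completes the proof. ∎

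**Proof of Proposition 1.** Fix $A$ of rank $d$ and $b$. The map $x\mapsto\mu\sum_ja_j/s_j$ on $\{s>0\}$ is the gradient of a strictly convex function, so it is injective. Its Jacobian matrix is $\mu H$. It sends $x$ to $c$ exactly when $x$ is the central point for $c$ with gap $\mu$. Apply the change-of-variables formula. ∎

**Proof of Proposition 2.** Fix $i$. In Proposition 1, replace the variable $b_i$ by $s_i$, and condition on $x$, $s_i$ and $(f_j)_{j\ne i}$. This fixes $y_i=\mu/s_i$, $H_{-i}$ and $F=\mu\sum_{j\ne i}a_j/s_j$, and we have $c=F+y_ia_i$. The conditional density of $a_i$ at $a$ is proportional to
$$\exp\Big\{-\frac{\|a-\bar a_i\|^2+(a^\top x+s_i-\bar b_i)^2+\|F+y_ia-\bar c\|^2}{2\sigma^2}\Big\}\Big(1+\frac{a^\top H_{-i}^{-1}a}{s_i^2}\Big).$$
The first factor is Gaussian, with covariance $\sigma^2B^{-1}$ where $B=(1+y_i^2)I+xx^\top$. Its mean is
$$a^*=a^\circ-y_iB^{-1}(F+y_ia^\circ-\bar c),\qquad a^\circ=\bar a_i-x\,\frac{\bar a_i^\top x+s_i-\bar b_i}{\|z\|^2}.$$
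The second factor, $Q$, is a sum of squares of affine functions. Under the Gaussian law it therefore satisfies $(\mathbb EQ^2)^{1/2}\le\sqrt3\,\mathbb EQ$. Hence an event of Gaussian probability $t$ has conditional probability at most $\sqrt{3t}$.

The vectors $\zeta=H_{-i}^{-1}F/\mu$ and $\zeta'=H_{-i}^{-1}(F+y_ia^*)$ are fixed by the conditioning. Except with probability $n^{-3}$,
$$|(a_i-a^*)^\top\zeta|\lesssim\sqrt L\|\zeta\|,\qquad|(a_i-a^*)^\top\zeta'|\lesssim\sqrt L\|\zeta'\|,\qquad\|a_i-a^*\|\lesssim\frac D{1+y_i}.$$
Let $\mathcal G(\mu)$ be $\mathcal G$ with these $n$ exceptional events removed, and work on $\mathcal G(\mu)$.

We have $\|a^\circ\|\le2+r_i\lesssim D$ and $F+y_ia^\circ-\bar c=c-\bar c-y_i(a_i-a^\circ)$. It follows that
$$\|a^*\|\lesssim1+r_i+y_iD,\qquad \|F+y_ia^*\|=\|c-y_i(a_i-a^*)\|\lesssim D .$$
The vector $\zeta$ is the least-squares coefficient of $\mathbf 1$ with row $i$ left out, so $\zeta^\top H_{-i}\zeta\le n$. By (5), $\|\zeta\|\lesssim\|z\|/\sigma$ and $\|\zeta'\|\lesssim D\|z\|^2/(\sigma^2n)$.

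The Sherman–Morrison formula gives two expressions for $u_i$:
$$u_i=\ell_i+(1-\ell_i)\frac{a_i^\top\zeta}{s_i}=(1-\ell_i)\frac{a_i^\top\zeta'+y_ia_i^\top H_{-i}^{-1}(a_i-a^*)}{\mu s_i}.$$
Put $\hat\mu=\mu/\|z\|=y_ir_i$. Taking the better of the two resulting bounds,
$$|u_i|\lesssim1+(1-\ell_i)\frac{\sqrt L+r_i+\hat\mu D/r_i}{r_i}\min\Big\{\frac1\sigma,\frac D{\sigma^2n\hat\mu}\Big\}\lesssim\frac1\sigma+(1-\ell_i)\Big(\frac{\sqrt L}{\sigma r_i}+\frac{dL}{\sigma^2nr_i^2}\Big).$$
For $r_i>r_0$, the last fraction is at most the one before it. ∎

**Proof of Proposition 3.** Put $r'=40r/\sigma$. If $r'>\delta$, then (6) follows from (c), so assume $r'\le\delta$. Fix $i$ and condition on all the data except $\lambda=\nu^\top f_i$, which is Gaussian with variance $\sigma^2$. Assume that $\mathcal G_i$ holds.

*The range of $\lambda$.* Let $I$ be the open set of $\lambda$ for which an interior pair exists. By (b), strict primal feasibility is preserved when $\lambda$ increases. Strict dual feasibility fails exactly when some unit vector $\xi$ has $A\xi\le0$ and $c^\top\xi\ge0$. By (b), applied to $(-\xi,0)$, such a certificate also remains valid when $\lambda$ increases. So $I$ is an interval.

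*The slack as a function of $\lambda$.* On $I$ define $\varsigma=s_i/\nu^\top z$, so that $r_i\le\varsigma\le40r_i/\sigma$. Let $\nu_a$ consist of the first $d$ coordinates of $\nu$, and put $g=\nu_a/\nu^\top z$ and $v=a_i/s_i-g$. Differentiating $\sum_ja_j/s_j=c/\mu$ gives $H\,dx/d\lambda=v/\varsigma$. The partial derivatives of $\varsigma$ are $1$ in $\lambda$ and $-\varsigma v$ in $x$. Hence
$$\varsigma'=1-v^\top H^{-1}v .$$
By (5) and (b), $g^\top H_{-i}^{-1}g\le\epsilon^2:=C/(\sigma^4n)$. By Sherman–Morrison and Cauchy–Schwarz, $|g^\top H^{-1}a_i|/s_i\le\epsilon\sqrt{1-\ell_i}$. Therefore
$$1\ge\varsigma'\ge(1-\ell_i)/2-3\epsilon^2\ge-1 .$$

Let $Z=\{\lambda\in I:\varsigma\le r'\}$. For an interval $Q$ of length $\delta$, integrating the derivative of $\min(\varsigma,r')$ over $Q\cap I$ gives
$$\int_{Q\cap Z}(1-\ell_i)\,d\lambda\le2r'+6\epsilon^2\delta .$$
Partition the line into such intervals. Within $4\sigma\sqrt L$ of its mean, the density of $\lambda$ varies by a bounded factor on each of them. Call $i$ *critical* if $\mathcal G_i$ holds and $Z$ has a point within $\delta$ of the actual $\lambda$. Summing over the intervals that meet $Z$,
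$$\mathbb E[\mathbb 1_{\mathcal G_i}(1-\ell_i)\mathbb 1\{r_i\le r\}]\lesssim(r'/\delta+\epsilon^2)\,\mathbb P(i\text{ is critical})+n^{-7}.$$

*Counting critical indices.* On $\mathcal G$ there are $O(dL)$ of them, as the following three cases show.

- If an interior pair exists, a critical index has $r_i\le\varsigma\le2\delta$, and (c) applies.
- If the primal program is not strictly feasible, Helly's theorem gives at most $d+1$ inconsistent strict inequalities. Every critical index is among them.
- If the dual program is not strictly feasible, fix a certificate $\xi$. For a critical index, moving $\lambda$ by at most $\delta$ invalidates it. So $f_i^\top(-\xi,0)\le\delta$, and (c) applies.

By Lemma 1 the expected number of critical indices is $O(dL)$, which proves (6).

Finally, apply (6) on the $O(L)$ dyadic scales between $r_0$ and $\delta$. On $\mathcal G$, the second term of $K$ has expectation $O(dL^3\sigma^{-3}+L\sigma^{-4})$. By Jensen's inequality and (6) at $r_0$, the third has expectation $O(dL\sigma^{-2})$. ∎

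**Proof of Proposition 4.** (i) The predictor has $\|p\|,\|q\|\lesssim h\sqrt n$. For small $h_0$ it preserves positivity, and by (3) it leaves $t=\|w/\mu-\mathbf 1\|\le1/4$. In a corrector, $\sqrt w\,p$ and $\sqrt w\,q$ are orthogonal, and their sum has squared norm at most $\mu t^2/(1-t)$. So $\|p\|_\infty,\|q\|_\infty\le1/3$, and the new value of $t$ is $\|wpq\|/\mu\le t^2$. After $J$ correctors the pair is centered.

(ii) Let $M=DK$. With infima over decompositions $v=v'+v''$, define
$$\|v\|_\circ=\inf\{\|v'\|+\sqrt M\|v''\|_\infty\},\qquad\|v\|_*=\inf\{\|v'\|+M\|v''\|_\infty\}.$$
Then $\|v\|_\infty\le\|v\|_\circ\le\|v\|_*$, $\ \|v\|\le\sqrt n\|v\|_*$, and $\|pq\|_*\le\|p\|_\circ\|q\|_\circ$.

*The Newton map.* Consider a pair whose slacks and products are within a factor $4$ of those of the central point. We claim that its least-squares map satisfies
$$\|p\|_\circ+\|q\|_\circ\lesssim\|\psi\|_*.\tag{7}$$
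Since $\|p\|\lesssim\|\psi\|$ and $q=\psi-p$, it suffices to show that $\|p\|_\circ\lesssim M$ when $\|\psi\|_\infty\le1$.

For this pair, one minus the $i$th leverage score is within a constant factor of $1-\ell_i=(1+a_i^\top H_{-i}^{-1}a_i/s_i^2)^{-1}$. By (5), the coefficient vector with row $i$ left out has norm $O(\|z\|/\sigma)$. The leave-one-out formula for the residual $q_i$, and Cauchy–Schwarz for the residual projection, give
$$|p_i|\lesssim1+\min\Big\{\frac{D(1-\ell_i)}{\sigma r_i},\ \sqrt{n(1-\ell_i)}\Big\}.$$
By (c), the entries with $r_i\le\delta$ have Euclidean norm $O(DK)$. The others are $O(D\sqrt L/\sigma^2)=O(\sqrt M)$. This proves (7).

*The predictor.* Split $u$ in the same way. Use Proposition 2 for $r_i>r_0$, and $|1-u_i|\le\sqrt{n(1-\ell_i)}$ otherwise. This gives $\|u\|_\circ\lesssim K+\sqrt M L/\sigma^2\lesssim K$. Also $\|\mathbf 1\|_\circ\le\sqrt M\le K$.

Let $\chi$ be the ratio of the slacks of the centered pair to the central slacks. The differences of slacks and of dual variables are orthogonal, so
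$$S:=\sum_i\frac{(\chi_i-1)^2}{\chi_i}=\sum_i\Big(\frac{w_i}\mu-1\Big)\frac{\chi_i-1}{\chi_i}\le\frac1{4n}\sqrt{\frac S{\min_i\chi_i}}.$$
This gives first $\min_i\chi_i\ge1-1/(4n)$, and then $\|\chi-\mathbf 1\|\lesssim1/n$. The least-squares maps of the two pairs thus differ by $O(1/n)$ in operator norm. So the predictor has $\|p+\alpha u\|\lesssim\alpha$, and $\|p\|_\circ+\|q\|_\circ\lesssim hK$.

*The correctors.* Let $t_j$ be the value of $\|w/\mu-\mathbf 1\|_*$ after the predictor and $j$ correctors. By (3) and (7), $t_0\le1/(4n)+Ch_0^2$ and $t_{j+1}\le Ct_j^2$, as long as (7) applies. The relative changes of the slacks sum to $O(h_0+\sum_jt_j)$. For small $h_0$ and large $C_0$, induction shows that (7) applies throughout and that $t_j\le2^{-2^j}$. The run is $1/2$-admissible, and $\sqrt n\,t_J\le1/(4n)$. ∎

**Proof of Theorem 1.** Attempts correspond to dyadic intervals of length at most one in $[0,k]$, in the variable $\log(\mu_0/\mu)$. Their number is $k$ plus twice the number of failures. By Proposition 4(i), only the $O(L)$ dyadic lengths $h>h_0/\sqrt n$ can fail, so there are always $O(k\sqrt n)$ attempts. If (4) fails, this is $O(kdL^3\sigma^{-4})$.

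Assume (4). There are $k/h$ intervals of length $h$, and each starts at a deterministic gap. By Propositions 2–4 and Markov's inequality, each is attempted and fails with probability $O(n^{-2}+hdL^3\sigma^{-4})$. The expected number of attempts is therefore $O(kdL^4\sigma^{-4})$. Each has at most $J+1\lesssim L$ steps. ∎

**Proof of Lemma 2.** Part (a) follows from (F2), $n\ge d^4$ and Gaussian norm bounds. Part (b) follows from (F2) with $t=C\sqrt{|I|L}$ and a union bound. Part (c) follows from (F2) and (F1), since $\mathbb P(a_i^\top\xi\ge1)>0.15$.

For (d), the direction of $c$ is uniform and independent of $A$. It lies within distance $1/2$ of a given subspace of dimension at most $d/4$ with probability $e^{-\Omega(d)}$. The number of index sets is at most $\exp\{\theta d\log(eC_1/\theta)+O(d/\sqrt L)\}$, so a small $\theta$ suffices. Since $d\ge CL$, all failure probabilities are $O(1/n)$. ∎

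Three consequences of Lemma 2 are used below. They hold for every set $R$ of outer indices with $|R^c|\lesssim d^2$ that are not wild at the feasible point considered:
$$|A\xi|_2^2\ge\frac{\|\xi\|^2}2,\qquad\frac1n\sum_{i\notin R}|a_i^\top\xi|\lesssim\Big(\frac{d^2}n\Big)^{3/4}\|\xi\|,\qquad\Big\|\frac1n\sum_{i\in R}\frac{a_i}{s_i}\Big\|\lesssim\rho.\tag{8}$$
The first follows from (a) and (b), and the second from (a) and Hölder's inequality. The third follows from (a), the second bound, and $|1/s-\mathbf 1|_2\lesssim\rho$.

**Proof of Lemma 3.** We have $w_i^+=w_i(1+p_i)(1+q_i)\le w_i(1+\psi_i/2)^2$. If $w_i\ge\mu$, this is at most $w_i$. Otherwise it is at most $(w_i+\mu)^2/(4w_i)\le\mu/\gamma$. So $w_i\le\mu_0/\gamma$ throughout. Since $1+q_i\le2+\psi_i\le2/\gamma$ and $w_i^+\ge\gamma\mu_*$, we get $1+p_i\ge1/\Gamma$.

Write $\Delta\mu=\mu^+-\mu\le0$. Equation (2) gives
$$\Delta y=\frac{\Delta\mu-\alpha e-wp}{s},\qquad e^+=(1-\alpha-\alpha p-p^2)e+p\Delta\mu-\mu p^2.\tag{9}$$
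On $R$ we have $|s_i-1|\le1/15$ and $|p_i|\le1/8$, so the coefficient of $e$ has absolute value at most $1-\alpha/2$. Also $|p|_8\lesssim\|\Delta x\|\le6\rho$.

Let $\Lambda=\sum_k\mu_k\|\Delta x_k\|$. Since $e_0=0$ and $\sum_k|\Delta\mu_k|\le\mu_0$, summing (9) yields
$$\sum_k\alpha_k|e_k|_2\lesssim\rho\mu_0+\rho\Lambda,\qquad\max_k|e_k|_8+\sum_k\alpha_k|e_k|_8\lesssim\rho\mu_0+\Lambda .$$

To bound $\Lambda$, use $\sum_i\Delta y_i\,a_i^\top\Delta x=0$. A term with $i\notin R$ equals $-\Delta y_i\Delta s_i\ge-w_i-w_i^+\ge-2\mu_0/\gamma$. On $R$ use (8), (9) and $w\ge\gamma\mu$. This gives
$$\mu\|\Delta x\|^2\lesssim(\rho|\Delta\mu|+\alpha|e|_2)\|\Delta x\|+\mu_0d^2/n .$$
Hence $\mu\|\Delta x\|\lesssim\rho|\Delta\mu|+\alpha|e|_2+\mu_0d/\sqrt n$. Summing over at most $d$ steps, $\Lambda\lesssim\rho\mu_0+\rho\Lambda$. As $\rho$ is small, $\Lambda\lesssim\rho\mu_0=C_2$. ∎

**Proof of Lemma 4.** At the starting point,
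$$\frac{c^\top x}{\mu_0}=\sum_i\frac{a_i^\top x}{b_i}+\sum_i\frac{(a_i^\top x)^2}{b_is_i}.$$
By Lemma 2 and regularity, $\|\sum_ia_i/b_i\|\lesssim\sqrt{nd}+n\rho^{3/2}+d/\rho\lesssim n\rho^{3/2}$. By (8), the last sum is at least a constant times $n\|x\|^2$. So $\|x\|\lesssim1/\mu_0+\rho^{3/2}$. By Lemma 2(c), at most $O(d(C_2^{-2}+\rho))$ inner indices have $a_i^\top x\ge\rho/4$. This is at most $\theta d/2$ for large $C_2$. The remaining inner slacks are at least $\rho/4>\Gamma\eta$.

Now consider an iterate with gap $\mu_*$. Let $S$ consist of the inner indices touched there and the outer indices wild there. We bound the terms of $c=\sum_iy_ia_i$ outside $S$.

On $R$ we have $|y|_1\lesssim\mu_*$ and, by Lemma 3, $|y|_2\lesssim1$. By Hölder's inequality,
$$\Big\|\frac1n\sum_{i\in R}y_ia_i\Big\|\lesssim|y|_{4/3}\le|y|_1^{1/2}|y|_2^{1/2}\lesssim\sqrt{\mu_*}.$$
The other outer indices outside $S$ have $y_i\lesssim\mu_0$, and the inner ones have $y_i\lesssim\mu_0/\eta$. By (8) and Lemma 2(c), they contribute $O(\mu_0n(d^2/n)^{3/4}+\mu_0d/\eta)=o(n)$.

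For small $\mu_*$, the distance from $c$ to the span of the rows in $S$ is thus less than $n/4$. Since $S$ has $O(d\rho^2)$ outer indices, Lemma 2(d) shows that it has more than $\theta d$ inner ones. ∎

**Proof of Proposition 5.** Let $R$ now consist of the outer indices that are never wild in either run. Put $X_j=\|x_j-\tilde x_j\|$, $V_j=|e_j-\tilde e_j|_2$ and
$$\epsilon=\sqrt{d/n}+(d^2/n)^{3/4}+d/(\eta n).$$
By (3), $|\mu_j-\tilde\mu_j|\le1/n$.

*Indices outside $R$.* At each time $j$, $\sum_i(y_i-\tilde y_i)a_i^\top(x-\tilde x)=0$. There are three kinds of index outside $R$.

- There are $O(d)$ indices outside $U$ that are inner or currently wild in one of the runs. Each term equals $-(y_i-\tilde y_i)(s_i-\tilde s_i)\ge-2\mu_0/\gamma$.
- The other outer indices have $y_i,\tilde y_i\lesssim\mu_0$, and (8) applies.
- Indices in $U$ have $y_i,\tilde y_i\lesssim\mu_0/\eta$, and Lemma 2(c) applies.

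It follows that
$$\frac1n\sum_{i\in R}(y_i-\tilde y_i)\,a_i^\top(x-\tilde x)\lesssim\mu_0(\epsilon^2+\epsilon X_j).\tag{10}$$
At time zero, $y=\mu_0/s$ and $\tilde y=\mu_0/\tilde s$. So (8) and (10) give $X_0\lesssim\epsilon$. Also $V_0=0$.

*One step on $R$.* By (9), $y_i^+$ and $e_i^+$ are functions of $(s_i,s_i^+,e_i)$ and of the scalars $(\mu,\Delta\mu,\alpha)$. Dropping the index,
$$\frac{\partial y^+}{\partial s^+}=-\frac w{s^2},\qquad\frac{\partial y^+}{\partial e}=\frac{1-\alpha-p}s,\qquad\frac{\partial y^+}{\partial s}=\frac{\alpha e-\Delta\mu+2wp}{s^2}.$$
Viewing $e^+$ as a function of $(e,p)$, we have $|\partial e^+/\partial e|\le1$ and $\partial e^+/\partial p=\Delta\mu-\alpha e-2wp$.

Integrate these derivatives along the segment between the arguments of the two runs at step $j$. On this segment $w\ge\gamma\mu_j/2$ and $|p|\le1/8$. The change in the scalars contributes $O(\mu_0/n)$ to each entry. By Hölder's inequality and Lemma 3, $|\alpha e-\Delta\mu+2wp|_4\lesssim\mu_j\tau_j$ on the segment, where
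$$\tau_j=\frac{|\Delta\mu_j|}{\mu_j}+\alpha_j|e_j|_8+\tilde\alpha_j|\tilde e_j|_8+\|\Delta x_j\|+\|\Delta\tilde x_j\|+\frac1d .$$
Constants may now depend on $\mu_*$. Lemma 3 gives $\tau_j\lesssim1$ and $\sum_j\tau_j\le\log(\mu_0/\mu_*)+O(1)$.

Since $|s_j-\tilde s_j|_4\lesssim X_j$, inequality (10) at time $j+1$ and the bounds on $e^+$ give
$$\mu_jX_{j+1}\le C'(V_j+\mu_0\epsilon+\tau_j\mu_jX_j),$$
$$V_{j+1}\le V_j+C'\tau_j\mu_j(X_j+X_{j+1})+C'\mu_0/n .$$

*Iteration.* Let $E_j=\max\{\mu_jX_j,\ C'(V_j+\mu_0\epsilon)\}$. Because $\mu_{j+1}\le\mu_j$ and $1/n\le\epsilon\tau_j$, the two inequalities imply $E_{j+1}\le(1+O(\tau_j))E_j$. Hence $X_k\le L^{O(1)}\epsilon$.

By Lemma 2(b), $\|a_i\|\lesssim\sqrt d$. Moreover
$$\sqrt d\,\epsilon=\frac d{\sqrt n}+\frac{d^2}{n^{3/4}}+\frac{d^{5/2}L^4}n .$$
So $\|a_i\|X_k\le\eta$ when $n\ge d^4L^C$ with $C$ large. ∎

**Proof of Theorem 2.** Let $T=\lfloor d/L\rfloor$. Suppose that Lemma 2 holds, that $b$ is regular, and that some admissible run from the central point with gap $\mu_0$ reaches gap at most $\mu_*$ within $T$ steps.

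*Reduction to a short run.* Shorten the first step that reaches this level, so that the gap becomes exactly $\mu_*$. The shortened step is admissible. Indeed, along the step $w_i-\gamma\mu$ is a nonnegative affine function plus a quadratic term with coefficient $\Delta s_i\Delta y_i$. If this coefficient is negative, the function is concave and nonnegative at both ends. Stop there, and append steps with $\alpha=0$ to obtain a short run with exactly $T$ steps.

*Patterns.* For inner $i$, let $t_i\in\{0,\dots,T,\infty\}$ be the first time that constraint $i$ is touched. By Lemma 4, the number $N$ of indices with $1\le t_i\le T$ is at least $\theta d/2$. The *pattern* of the run consists of $(t_i)_{i\le m}$ and of its parameters $\alpha_j,\beta_j$, rounded down to multiples of $n^{-2}$. For given $N$ there are at most $3^mT^N(n^2+1)^{2T}$ patterns.

*The probability of one pattern.* Fix $A$, $c$, the outer offsets and a pattern. Let $\mathcal B$ be the set of inner offset vectors for which some short run has this pattern. This set and its coordinate projections are semialgebraic, hence measurable.

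Let $1\le k\le T$, and suppose that $b,\tilde b\in\mathcal B$ agree on $\{i:t_i<k\}$. The remaining inner constraints have slack above $\Gamma\eta$ before time $k$. By Lemma 3, they have slack above $\eta$ at time $k$. Proposition 5 therefore applies, and for every $i$ with $t_i=k$,
$$|b_i-\tilde b_i|\le\Gamma\eta+|a_i^\top(x_k-\tilde x_k)|\le2\Gamma\eta .$$
So, given the offsets with $t_i<k$, each offset with $t_i=k$ is confined to an interval of length $2\Gamma\eta$. The inner offsets are independent, with densities at most $1/\rho$. By Fubini's theorem, $\mathcal B$ has probability at most $(2\Gamma\eta/\rho)^N$.

*Conclusion.* Since $2T\Gamma\eta/\rho\le1/L$, the probability that some pattern occurs is at most
$$m\,3^m(n^2+1)^{2T}L^{-\theta d/2}\le e^{O(d)}L^{-\theta d/2}\le1/n .$$
Together with Lemma 2 and the regularity of $b$, the total failure probability is $O(1/n)$. This is an average over the inner means $\bar b_i$, so some fixed choice of them achieves it. Finally, $\mu_0/\mu_*\le CL$ for large $C$, and undoing the rescaling proves the theorem. ∎
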